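\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb,enumerate}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\Ba}{\mathbb{B}}
\newcommand{\Hs}{\mathbb{H}}
\newcommand{\Ric}{\operatorname{Rc}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dist}{\operatorname{dist}}
\renewcommand{\div}{\operatorname{div}}
\newcommand{\hc}{\mathring{h}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\title[Rigidity of large stable CMC hypersurfaces]{Rigidity of large volume preserving stable CMC hypersurfaces in initial data sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $(M,g)$ be an asymptotically flat manifold of any dimension $n\geq3$ with \emph{non-negative} scalar curvature, and let $K\subset M$ be compact. We prove that every sufficiently large region bounded by a connected volume preserving stable constant mean curvature hypersurface that meets $K$ is isometric to a Euclidean ball. Arbitrarily large regions of this kind exist if and only if $K$ meets a Euclidean half-space in $M$. This gives the sharp form of theorems of M.~Eichmair and J.~Metzger \cite{EM12} and of A.~Carlotto, O.~Chodosh, and M.~Eichmair \cite{CCE} in dimension three, and extends them to all dimensions. We also extend the uniqueness theorem of J.~Qing and G.~Tian \cite{QT} to all dimensions and to general asymptotics.
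\end{abstract}

\maketitle

\section{Introduction}

In 1984, J.~L.~Barbosa and M.~do Carmo \cite{BdC} showed that round spheres are the only closed hypersurfaces of $\R^n$ that are stable critical points of area under a volume constraint. Such a sphere can be placed anywhere. G.~Huisken and S.-T.~Yau \cite{HY} discovered that positive mass removes this freedom. The end of an asymptotically Schwarzschild $3$-manifold is foliated by stable constant mean curvature spheres, and these are unique among the spheres that enclose the center and stay far away from it. Whether a large stable surface can pass \emph{through} the center, where the metric is arbitrary, is a global question about scalar curvature. We answer it here in every dimension. We begin with our terminology.

\begin{definition}\label{def:ids}
An initial data set is a connected, orientable, complete, smooth Riemannian manifold $(M,g)$ of dimension $n\geq3$ with integrable scalar curvature $R$, whose boundary is empty or compact and minimal, and which has the following property. The complement of a compact subset of $M$ is diffeomorphic to $\{x\in\R^n:|x|>\frac12\}$, and in this chart $g=\delta+\sigma$ with
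\[
|\sigma|+r|\partial\sigma|+r^2|\partial^2\sigma|\leq Cr^{-\tau}\qquad\text{for some }\tau>\tfrac{n-2}{2},
\]
where $r=|x|$. The mass of $(M,g)$ is
\[
m=\frac{1}{2(n-1)|\Sp^{n-1}|}\lim_{t\to\infty}\int_{\{r=t\}}(\div\sigma-d\tr\sigma)(\partial_r).
\]
\end{definition}

We extend $r$ to $M$ so that $r<1$ off $\{|x|\geq1\}$, and we write $B_t=\{r<t\}$. Decreasing $\tau$, we always assume that $\tau<n-2$ and that $\tau$ is not an integer. Closed minimal hypersurfaces in the interior of $M$ are allowed.

\begin{definition}
A stable CMC region is a smooth, compact, connected domain $\Omega\subset M$ whose boundary consists of a connected closed embedded hypersurface $\Sigma$ and possibly some components of $\partial M$, where $\Sigma$ has constant mean curvature $H=\div_\Sigma\nu$ and
\[
\int_\Sigma\big(|h|^2+\Ric(\nu,\nu)\big)w^2\leq\int_\Sigma|\nabla w|^2\qquad\text{whenever }\int_\Sigma w=0.
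\]
Here $\nu$ is the outward unit normal and $h$ is the second fundamental form. We refer to $\Sigma$ as the outer boundary of $\Omega$.
\end{definition}

When $n=3$, we say that $(M,g)$ has \emph{horizon boundary} if its only closed minimal surfaces are the components of $\partial M$. M.~Eichmair and J.~Metzger \cite{EM12} proved that, if moreover $\tau=1$ and $R>0$ everywhere, then connected closed volume preserving stable CMC surfaces of large area avoid any given compact set. The strongest result in this direction that we know of is due to A.~Carlotto, O.~Chodosh, and M.~Eichmair:

\begin{theorem}[{\cite[Theorem 1.10]{CCE}}]\label{thm:CCE}
Let $(M,g)$ be a $3$-dimensional initial data set with horizon boundary and $R\geq0$. Assume that $(M,g)$ contains no properly embedded totally geodesic flat plane along which $R$ vanishes. Given a compact set $K$, every connected closed volume preserving stable CMC surface of sufficiently large area is disjoint from $K$.
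\end{theorem}

The study of spheres that enclose the center was continued after \cite{HY} by J.~Qing and G.~Tian \cite{QT}, S.~Ma \cite{Ma}, and C.~Nerz \cite{Nerz}, among others. The most general results are those of M.~Eichmair and T.~Koerber. They assume that
\begin{equation}\label{eq:extra}
r^3|\partial^3\sigma|\leq Cr^{-\tau}\qquad\text{and}\qquad R=o(r^{-n}).
\end{equation}

\begin{theorem}[\cite{EK24}]\label{thm:EK}
Let $(M,g)$ be an initial data set that satisfies \eqref{eq:extra} and has $m\neq0$.
\begin{enumerate}[(i)]
\item The complement of a compact set carries a canonical foliation by CMC spheres. The leaves are stable if and only if $m>0$.
\item There is $\epsilon>0$ such that, for large $t$, every CMC hypersurface that is the normal graph of a function $u$ over $\partial B_t$ with $t^{-1}|u|+|\nabla u|+t|\nabla^2u|<\epsilon$ is a leaf.
\item If $n=3$, $R\geq0$, and $m>0$, then every stable CMC sphere that encloses a sufficiently large ball $B_t$ is a leaf.
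\end{enumerate}
\end{theorem}

Part (ii) is the local uniqueness that comes from the Lyapunov--Schmidt reduction in \cite[Section 2]{EK24}. Stronger conclusions are known for asymptotically Schwarzschild $3$-manifolds \cite{CE22} and for isoperimetric regions \cite{CESY,EM13,EK23}. To our knowledge, no analogue of Theorem \ref{thm:CCE} or of Theorem \ref{thm:EK} (iii) was known when $n\geq4$.

We remove the hypothesis on planes from Theorem \ref{thm:CCE}, along with the restriction on the dimension, and we identify all exceptions to its conclusion. Our main result is the following.

\begin{theorem}\label{thm:main}
Let $(M,g)$ be an initial data set of dimension $n\geq3$ with $R\geq0$, and let $K\subset M$ be compact. There is $L>1$ such that every stable CMC region that is not contained in $B_L$ and whose outer boundary meets $K$ is isometric to a Euclidean ball.
\end{theorem}

The theorem applies in particular to all regions of sufficiently large volume. By a \emph{Euclidean half-space in $M$} we mean the image of an isometric embedding of $\Hs=\{x\in\R^n:x_n\geq0\}$.

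\begin{corollary}\label{cor:iff}
Let $(M,g)$ be an initial data set with $R\geq0$, and let $K\subset M$ be compact. There are stable CMC regions of arbitrarily large diameter whose outer boundaries meet $K$ if and only if $K$ meets a Euclidean half-space in $M$.
\end{corollary}

In the setting of \cite{EM12,CCE}, size can be measured by area and the surface need not be assumed to bound:

\begin{corollary}\label{cor:three}
Let $(M,g)$ be a $3$-dimensional initial data set with horizon boundary and $R\geq0$, and let $K\subset M$ be compact. There is $A>0$ such that every connected closed volume preserving stable CMC surface of area at least $A$ that meets $K$ bounds a region isometric to a Euclidean ball. If $K$ meets no Euclidean half-space, then $A$ can be chosen so that there is no such surface.
\end{corollary}

We make no claim of this kind about area when $n\geq4$. Our method also treats regions that contain the center. Here the sign of $R$ plays no role. The next theorem therefore removes the assumption $R\geq0$ from Theorem \ref{thm:EK} (iii) even when $n=3$.

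\begin{theorem}\label{thm:center}
Let $(M,g)$ be an initial data set of dimension $n\geq3$ that satisfies \eqref{eq:extra} and has $m\neq0$. There is $t>1$ such that the outer boundary of every stable CMC region that contains $B_t$ is a leaf of the canonical foliation.
\end{theorem}

Together, these results classify the large stable CMC regions that do not drift off to infinity:

\begin{theorem}\label{thm:global}
Let $(M,g)$ be an initial data set of dimension $n\geq3$ that satisfies \eqref{eq:extra} and has $R\geq0$ and $m>0$. Given a compact set $K$, there is $L>1$ such that every stable CMC region that meets $K$ and is not contained in $B_L$ is either bounded by a leaf of the canonical foliation or isometric to a Euclidean ball. In particular, if the curvature tensor does not vanish at $p$, then every large stable CMC region containing $p$ is bounded by a leaf.
\end{theorem}

\noindent{\bf Example} (Localized initial data): A.~Carlotto and R.~Schoen \cite{CS} constructed initial data sets with $R\geq0$ and $m>0$ that contain a Euclidean half-space. Every round ball in this half-space is a stable CMC region, so the balls in Theorems \ref{thm:main} and \ref{thm:global} do occur. Theorem \ref{thm:CCE} gives no information about these manifolds. The compact set $K$ cannot be dispensed with either, in view of the outlying stable spheres found in \cite{BE,CE20}.

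\subsection*{Structure of this paper}
In Section \ref{sec:blowdown} we show that large stable CMC regions blow down to a round ball, and we prove a decay estimate for their traceless second fundamental form. We use the mechanism behind R.~Reilly's eigenvalue inequality \cite{Reilly1} where earlier work uses the Christodoulou--Yau estimate. No Bernstein theorem is needed, which is why all dimensions can be treated. In Section \ref{sec:balancing} we derive a balancing identity. It descends from the flux computations in \cite{HY,QT,Ma,CE22,EK24}. In Section \ref{sec:halfspace} we use it to show that regions whose boundaries meet $K$ converge to a Euclidean half-space. The idea is that the limit has zero mass in the sense of S.~Almaraz, E.~Barbosa, and L.~de Lima \cite{ABL}. As the limit is not known to be regular, we prove the rigidity statement that we need directly. In Section \ref{sec:ball} we prove a rigidity theorem for almost Euclidean balls whose curvature is concentrated near one boundary point. The proofs of the results above are completed in Section \ref{sec:proofs}. Appendix \ref{app:codazzi} contains a Liouville theorem and Appendix \ref{app:gauge} a construction of harmonic coordinates.

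We write $a\lesssim b$ or $a=O(b)$ for bounds with constants that do not depend on the index of the sequence under consideration, nor on the cut-off radius $s$ used below. We use the compactness and regularity theorems of W.~Allard as presented in \cite{Simon}.

\section{Blow down and curvature decay}\label{sec:blowdown}

In this section and the next, $(M,g)$ is an initial data set with no condition on the sign of $R$. We fix a compact set $K$ and a sequence of stable CMC regions $\Omega_i$, with outer boundaries $\Sigma_i$, such that
\[
\Omega_i\cap K\neq\emptyset\qquad\text{and}\qquad L_i:=\max_{\Omega_i}r\to\infty.
\]
We pass to subsequences freely, take $i$ large, and often omit the index.

Comparison with $\partial B_L$ at an outermost point gives $H\geq(n-1)/(2L)$. Thus
\[
\lambda:=(n-1)/H\in(0,2L].
\]
Fix a large $r_0$. The usual monotonicity formula gives
\begin{equation}\label{eq:lower}
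|\Sigma\cap B(x,t)|\gtrsim t^{n-1}\quad\text{for }x\in\Sigma\setminus B_{r_0}\text{ and }t\leq\min\{\lambda,|x|/2\}.
\end{equation}
Let $\varphi$ be a smooth non-decreasing function of $r$ with $\varphi=0$ for $r\leq r_0/2$ and $\varphi=1$ for $r\geq r_0$. Put $Y=\varphi\,r\nabla r$. The term $\varphi'r|\nabla^\Sigma r|^2$ in $\div_\Sigma Y$ is non-negative, so
\begin{equation}\label{eq:divY}
\div_\Sigma Y\geq(n-1-Cr^{-\tau})\varphi
\end{equation}
with $C$ independent of $r_0$.

\begin{lemma}\label{lem:diam}
We have $L\lesssim\lambda$ and $\int_\Sigma\varphi\lesssim\lambda^{n-1}$. In particular, $\lambda_i\to\infty$.
\end{lemma}

\begin{proof}
By \eqref{eq:divY},
\begin{equation}\label{eq:crude}
\int_\Sigma\varphi\lesssim\int_\Sigma\div_\Sigma Y=H\int_\Omega\div Y\lesssim L^n/\lambda.
\end{equation}
It remains to bound $L/\lambda$. We may assume that $\lambda\leq L/100$. If $\Sigma$ were disjoint from $B_{L/5}$, then $\Omega\supset B_{L/5}$, and comparison at an innermost point of $\Sigma$ would give $\lambda\geq L/10$. So $\Sigma$ crosses both shells $\{L/5<r<2L/5\}$ and $\{3L/5<r<4L/5\}$.

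In one of these shells, the stability inequality holds for all compactly supported functions. Otherwise, a combination of two counterexamples would have mean zero. In this shell, $|h|^2+\Ric(\nu,\nu)\geq(n-1)/(2\lambda^2)$. Let $\eta$ be a cut-off function supported in the shell, equal to $1$ on its middle third, with $|\nabla\eta|\lesssim1/L$. Testing with $\eta^k$ gives
\[
\int_\Sigma\eta^{2k}\lesssim(\lambda/L)^2\int_{\Sigma\cap\{\eta>0\}}\eta^{2k-2},\qquad k=1,\dots,n.
\]
With \eqref{eq:lower} and \eqref{eq:crude} we obtain $\lambda^{n-1}\lesssim\int_\Sigma\eta^{2n}\lesssim(\lambda/L)^n\lambda^{n-1}$.
\end{proof}

\begin{lemma}\label{lem:mono}
There are $C_0,\epsilon_0>0$ such that
\[
J(t)=\int_{\Sigma\cap B_t}\big(1-C_0r^{-\tau}-C_0r/\lambda\big)\varphi
\]
satisfies $t_1^{1-n}J(t_1)\leq e^{C(t_1^{-\tau}+t_2/\lambda)}\,t_2^{1-n}J(t_2)$ for $r_0\leq t_1\leq t_2\leq\epsilon_0\lambda$. Moreover, $|\Sigma\cap(B_t\setminus B_{r_0})|\lesssim t^{n-1}$ for all $t$.
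\end{lemma}

\begin{proof}
Integrate \eqref{eq:divY} over $\Sigma\cap B_t$ and use $H|Y|\lesssim\varphi r/\lambda$. For a suitable $C_0$ and almost every $t\geq r_0$, we get $(n-1)J(t)\leq t\int_{\Sigma\cap\partial B_t}|\nabla^\Sigma r|$. Take $r_0$ so large and $\epsilon_0$ so small that the weight in $J$ lies in $[\frac12,1]$ for $r_0/2\leq r\leq\epsilon_0\lambda$. The co-area formula gives
\[
(n-1)J(t)\leq t\,(1+Ct^{-\tau}+Ct/\lambda)\,J'(t).
\]
The first claim follows by integration. The second follows from the first and Lemma \ref{lem:diam}.
\end{proof}

\begin{proposition}\label{prop:sphere}
There is $\xi\in\R^n$ with $|\xi|\leq1$ such that, locally in $\R^n\setminus\{0\}$, the regions $\lambda_i^{-1}\Omega_i$ converge to the unit ball with center $\xi$. The hypersurfaces $\lambda_i^{-1}\Sigma_i$ converge to its boundary in $C^{2,\beta}$, $0<\beta<1$, with multiplicity one.
\end{proposition}

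\begin{proof}
The area measures of $\lambda_i^{-1}\Sigma_i$, lifted by the unit normal, converge to a measure $\mu$ on $(\R^n\setminus\{0\})\times\Sp^{n-1}$. By \eqref{eq:lower} and the preceding lemmas, $\mu$ is finite and non-zero, it has bounded support, and $\mu(\{|x|<t\})\lesssim t^{n-1}$. The rescaled hypersurfaces have $H=n-1$ and $|h|^2\geq n-1$. For vector fields $X$ and functions $w$ compactly supported in $\R^n\setminus\{0\}$, we obtain in the limit
\begin{gather*}
\int\big(\div X-\langle D_\nu X,\nu\rangle\big)\,d\mu=(n-1)\int\langle X,\nu\rangle\,d\mu,\\
(n-1)\int w^2\,d\mu\leq\int\big(|Dw|^2-\langle Dw,\nu\rangle^2\big)\,d\mu\qquad\text{if }\int w\,d\mu=0.
\end{gather*}
(Before passing to the limit, correct the mean of $w$ by a small multiple of a fixed bump function.) Since $n-1\geq2$, a logarithmic cut-off at the origin extends both statements to all $X,w$ of class $C^1(\R^n)$.

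Let $\xi$ be the center of mass of $\mu$. Take $X=x-\xi$, take $w=x_j-\xi_j$, and sum over $j$. This gives
\[
\int\langle x-\xi,\nu\rangle\,d\mu=\int d\mu\geq\int|x-\xi|^2\,d\mu.
\]
Hence $\int|x-\xi-\nu|^2\,d\mu\leq0$, and $\nu=x-\xi$ almost everywhere.

By \eqref{eq:lower}, away from the origin the hypersurfaces $\lambda_i^{-1}\Sigma_i$ accumulate only on the unit sphere about $\xi$. So $\lambda_i^{-1}\Omega_i$ converges to a set $\Omega_\infty$ that is either the unit ball about $\xi$ or empty. The divergence theorem gives $\int\langle X,x-\xi\rangle\,d\mu=\int_{\Omega_\infty}\div X$. As $\mu\neq0$, the set $\Omega_\infty$ is the ball and $\mu$ projects to the area measure of the sphere. Allard's theorem and Schauder estimates give the asserted convergence. Finally, $|\xi|\leq1$ because $\Omega_i$ is connected and meets $K$.
\end{proof}

\begin{lemma}\label{lem:neck}
Given $\epsilon>0$, there is $r_1\geq r_0$ such that the following holds for large $i$ and all $t\in[r_1,\lambda_i/r_1]$. In $\{\frac18<|x|<8\}$, the hypersurface $t^{-1}\Sigma_i$ agrees with a graph of $C^{2,\beta}$ norm less than $\epsilon$ over an affine hyperplane.
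\end{lemma}

\begin{proof}
Suppose that $t_i\to\infty$ and $t_i/\lambda_i\to0$. A subsequence of $t_i^{-1}\Sigma_i$ converges in $\R^n\setminus\{0\}$ to a stationary integral varifold $V$. Apply Lemma \ref{lem:mono} with $t_1=at_i$ and $t_2=b\lambda_i$, let $i\to\infty$, and then let $b\to0$. By Proposition \ref{prop:sphere}, the mass of $V$ in $\{|x|<a\}$ is at most that of a flat disk of radius $a$, for every $a>0$. Hence $V$ is stationary across the origin and has density at most one at infinity. By monotonicity, $V$ is zero or a hyperplane of multiplicity one. Allard's theorem and Schauder estimates complete the proof.
\end{proof}

We fix a small $\epsilon$, and we will enlarge $r_1$ a finite number of times. Proposition \ref{prop:sphere} and Lemma \ref{lem:neck} have the following consequences.
\begin{enumerate}[(a)]
\item We have $|h|\lesssim1/r$ on $\Sigma\setminus B_{r_1/2}$.
\item Any $x,x'\in\Sigma\setminus B_{r_1}$ with $|x'|\leq|x|$ are joined by a curve in $\Sigma\cap(B_{2|x|}\setminus B_{|x'|/2})$ whose length inside $B_t$ is $O(t)$ for every $t$.
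\end{enumerate}
To obtain (b), move outward from $x'$ one dyadic shell at a time. Then use that a hyperplane or a sphere meets a shell in a connected set.

\begin{proposition}\label{prop:decay}
The traceless second fundamental form satisfies $|\hc|\lesssim r^{-1-\tau}$ on $\Sigma_i\setminus B_{r_1/2}$.
\end{proposition}

\begin{proof}
Suppose that the maximum $\Theta_i$ of $r^{1+\tau}|\hc|$ on this set tends to infinity. Let it be attained at $x_i$. By (a), $t_i=|x_i|\to\infty$. Away from the origin, $t_i^{-1}\Sigma_i$ converges in $C^2$ to a hyperplane or a round sphere $S$. Let $T_i$ be the traceless second fundamental form of the rescaled hypersurface, divided by $\Theta_it_i^{-\tau}$. Then $|T_i|\leq|x|^{-1-\tau}$, with equality at $x_i/t_i$. Since $H$ is constant, the Codazzi equations give, locally uniformly,
\[
\nabla_a(T_i)_{bc}-\nabla_b(T_i)_{ac}=O(\Theta_i^{-1}),\qquad\tr T_i=0.
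\]
In graphical coordinates the induced metrics $\gamma$ are bounded in $C^1$. These equations then show that $\partial_a(\gamma^{ab}\partial_b(T_i)_{cd})$ is the divergence of a bounded field. So the $T_i$ are locally uniformly H\"older continuous. A subsequence converges to a non-zero traceless Codazzi tensor $T$ on $S\setminus\{0\}$ with $|T|\leq|x|^{-1-\tau}$. This contradicts Lemma \ref{lem:liouville}.
\end{proof}

\begin{corollary}\label{cor:graph}
There are closed Euclidean balls $D_i$ of radius $\lambda_i$ and center $c_i$, with $c_i/\lambda_i\to\xi$, such that the following holds after enlarging $r_1$. Outside $B_{r_1}$, the hypersurface $\Sigma_i$ agrees with the outward normal graph of a function $u_i$ over $S_i=\partial D_i$, the region $\Omega_i$ agrees with the region inside this graph, and
\begin{equation}\label{eq:u}
|u_i|+r|\nabla u_i|+r^2|\nabla^2u_i|\lesssim r^{1-\tau}.
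\end{equation}
\end{corollary}

\begin{proof}
By (a) and Proposition \ref{prop:decay}, the Euclidean shape operator of $\Sigma$ is $\lambda^{-1}\mathrm{Id}+O(r^{-1-\tau})$. Let $\bar\nu$ be the Euclidean normal. Choose $c$ so that $w=\bar\nu-(x-c)/\lambda$ vanishes at an outermost point $x^*$ of $\Sigma$. Then $|dw|\lesssim r^{-1-\tau}$, and integration along the curves in (b) gives $|w|\lesssim r^{-\tau}$. For the function $u=|x-c|-\lambda$ on $\Sigma$ it follows that
\[
|u|\lesssim\lambda r^{-\tau},\qquad|\nabla u|\lesssim r^{-\tau},\qquad|\nabla^2u|\lesssim r^{-1-\tau}.
\]
If $\tau>1$, integration from $x^*$ gives $|u|\lesssim r^{1-\tau}$. If $\tau<1$, let $x_*$ be an innermost point of $\Sigma\setminus B_{r_1}$. By (b), $|u-u(x_*)|\lesssim r^{1-\tau}$, so $|u(x_*)|\lesssim\lambda^{1-\tau}$. Move $c$ by this amount so that $u(x_*)=0$. This changes $w$ by $O(\lambda^{-\tau})$. The estimates above persist, and now $|u|\lesssim r^{1-\tau}$.

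Where $r$ is large, the radial projection from $c$ onto $S$ is therefore a local diffeomorphism on $\Sigma$ that moves points by $O(r^{1-\tau})$. By Proposition \ref{prop:sphere} and Lemma \ref{lem:neck}, two points with the same image lie on a single sheet transverse to the radial direction, and hence coincide. The image is open and closed in the connected set $S\setminus B_t$ when $t$ is a large fixed radius. Since $\bar\nu$ points out of $\Omega$, the corollary follows.
\end{proof}

\section{A balancing identity}\label{sec:balancing}

Let $S=\partial D$ be a Euclidean sphere with center $c$ and radius $\lambda$. For a symmetric $2$-tensor $k$ and a function $v$ on $S$, put
\begin{align*}
\dot R(k)&=\div\div k-\Delta\tr k,\\
\dot H(k,v)&=\tfrac12\big[(d\tr k-\div k)(\nu)-\div_S(k(\nu,\cdot)^\top)-\lambda^{-1}\tr_Sk\big]\\
&\qquad-\Delta_Sv-(n-1)\lambda^{-2}v.
\end{align*}
All operations here are Euclidean. We also allow hyperplanes, for which $\lambda=\infty$. These expressions are the linearizations of scalar curvature and mean curvature. Suppose that $k$ decays like $\sigma$, that $v$ satisfies \eqref{eq:u}, and that $r\lesssim\lambda$. Taylor expansion at scale $r$ gives
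\begin{equation}\label{eq:taylor}
\begin{aligned}
R(\delta+k)&=\dot R(k)+O(r^{-2-2\tau}),\\
H(\delta+k,\operatorname{graph}v)&=(n-1)/\lambda+\dot H(k,v)+O(r^{-1-2\tau}).
\end{aligned}
\end{equation}
In particular, in the situation of Corollary \ref{cor:graph},
\begin{equation}\label{eq:lin}
\dot R(\sigma)=R+O(r^{-2-2\tau})\qquad\text{and}\qquad\dot H(\sigma,u)=O(r^{-1-2\tau}).
\end{equation}

Fix a smooth function $\chi$ with values in $[0,1]$ that vanishes on $[0,1]$ and equals $1$ on $[2,\infty)$. Let $\chi_s=\chi(r/s)$ and $A_s=\{s/2\leq r\leq3s\}$.

\begin{lemma}\label{lem:flux}
Let $a\in\R^n$ with $|a|\leq1$, let $f=\langle x-c_i,a\rangle/\lambda_i$, and let $s\geq2r_1$. Then
\[
\Big|\int_{D_i\cap A_s}f\,\dot R(\chi_s\sigma)+2\int_{S_i\cap A_s}f\,\dot H(\chi_s\sigma,\chi_su_i)\Big|\lesssim s^{n-2-2\tau}+\int_{M\setminus B_s}|R|.
\]
The right-hand side tends to zero as $s\to\infty$.
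\end{lemma}

\begin{proof}
Let $k$ and $v$ be smooth on $D$ and $S$. Since $f$ is affine,
\[
\int_Df\dot R(k)=\int_Sf(\div k-d\tr k)(\nu)-k(Df,\nu)+\tr k\,\partial_\nu f.
\]
On $S$ we have $\Delta_Sf+(n-1)\lambda^{-2}f=0$ and $\partial_\nu f=f/\lambda$. Integrating by parts on $S$, we find
\[
\int_Df\dot R(k)+2\int_Sf\dot H(k,v)=\int_S\tr_Sk\,(\partial_\nu f-f/\lambda)=0.
\]
Apply this with $(k,v)=(\chi_s\sigma,\chi_su)$. The integrands vanish where $r<s/2$. Where $r>3s$, use \eqref{eq:lin}, $|f|\leq1$, and $|S\cap B_t|\lesssim t^{n-1}$.
\end{proof}

\begin{proposition}\label{prop:centered}
If every $B_t$ is contained in $\Omega_i$ for large $i$, then $m\,\xi=0$.
\end{proposition}

\begin{proof}
Fix $s$. For large $i$, the shell $A_s$ lies in the interior of $D_i$, and $f\to-\langle\xi,a\rangle$ on $A_s$. The integral $\int_{A_s}\dot R(\chi_s\sigma)$ equals the flux integral over $\{r=3s\}$ in the definition of $m$. Let $i\to\infty$ and then $s\to\infty$ in Lemma \ref{lem:flux}.
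\end{proof}

\section{Non-negative scalar curvature and the limiting half-space}\label{sec:halfspace}

We keep the sequence of Section \ref{sec:blowdown}. We now assume in addition that $R\geq0$ and that $\Sigma_i\cap K\neq\emptyset$. This section is devoted to the following proposition.

\begin{proposition}\label{prop:half}
There is a properly embedded Euclidean half-space $P\subset M\setminus\partial M$ such that a subsequence of the regions $\Omega_i$ converges to $P$, and $\Sigma_i$ converges to $\partial P$ locally smoothly with multiplicity one.
\end{proposition}

Since $\Sigma_i$ is connected, the spheres $S_i$ stay within bounded distance of the origin. So $|\xi|=1$. After a rigid motion of the chart, which affects none of our estimates, we may assume that $\xi=e_n$ and that $D_i$ converges locally to $\Hs$. Outside $B_{r_1}$, the hypersurface $\Sigma_i$ is locally the outward normal graph over $\partial\Hs$ of a function $v_i$. These functions converge locally in $C^2$ to a function $u$ that satisfies \eqref{eq:u} and whose graph is minimal.

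Let $Z$ be the local Hausdorff limit of the $\Sigma_i$. Let $U$ be the component of $M\setminus(Z\cup\partial M)$ that contains the part of the end above the graph of $u$. Each compact subset of $U$ lies in $\Omega_i$ for large $i$. At this stage we know nothing about $Z$ inside $B_{r_1}$.

We compactify in the manner of J.~Lohkamp \cite{Lohkamp}. Fix a large $s$ and take $i$ large. Where $r\geq s/2$, replace $g$ by $\delta+(1-\chi_s)\sigma$ and replace $\Sigma_i$ by the graph of $(1-\chi_s)v_i$. The resulting manifold agrees with $\Omega_i$ in $B_{s/2}$ and with Euclidean $\Hs$ outside $B_{3s}$. Discard the part of its end that lies outside $\{|x_j|\leq4s\text{ for all }j\}$, and identify opposite vertical faces. We obtain a smooth, compact, connected manifold $N=N_{i,s}$. One component of $\partial N$ is the flat torus $T=\{x_n=4s\}$. The double of $N$ is the connected sum of the $n$-torus with a closed manifold.

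Below, curvatures refer to $N$, and $A=N\cap A_s$, $A'=\partial N\cap A_s$. Up to the end of the proof of Lemma \ref{lem:parallel}, $o(1)$ denotes a quantity with $\lim_{s\to\infty}\limsup_{i\to\infty}|o(1)|=0$. Off $A$ we have $R\geq0$ and $H\geq0$. On $A$ and $A'$ we have $|\Ric|\lesssim s^{-2-\tau}$ and $|H|\lesssim s^{-1-\tau}$.

Take $a=-e_n$ in Lemma \ref{lem:flux}. Then $f\to1$ on $A_s$ as $i\to\infty$. Write
\[
\big((1-\chi_s)\sigma,(1-\chi_s)u\big)=(\sigma,u)-(\chi_s\sigma,\chi_su)
\]
and use \eqref{eq:taylor} and \eqref{eq:lin}. Since $A$ differs from $\Hs\cap A_s$ by a set of volume $O(s^{n-\tau})$, we obtain
\begin{equation}\label{eq:zero}
\int_AR+2\int_{A'}H=o(1).
\end{equation}
This is the form in which we use that the limit has zero mass.

We also need a Hardy inequality. If $w\in W^{1,2}(N)$ has mean $\bar w$ over $T$, then
\begin{equation}\label{eq:hardy}
\int_{N\setminus B_{r_1}}\frac{(w-\bar w)^2}{r^2}+\int_{\partial N\setminus B_{r_1}}\frac{(w-\bar w)^2}{r}\leq C\int_{N\setminus B_{r_1}}|\nabla w|^2,
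\end{equation}
where $C$ is independent of $r_1$, $s$, and large $i$. To see this, divide $N\setminus B_{r_1}$ into dyadic shells, with $T$ in the outermost one. After scaling, the Poincar\'e and trace inequalities hold uniformly on these shells. Let $w_j$ be the mean of $w$ on the shell of radius $2^j$, and let $E_j$ be its energy on this shell and the next. Then $|w_j-w_{j+1}|^2\lesssim2^{j(2-n)}E_j$. Because $n>2$, this gives $\sum_j2^{j(n-2)}|w_j-\bar w|^2\lesssim\sum_jE_j$, and \eqref{eq:hardy} follows.

The global input is the following theorem of R.~Schoen and S.-T.~Yau. For $n\leq7$ it goes back to \cite{SY79b}. A different proof in all dimensions, which builds on \cite{BW}, is given in \cite[Theorem A]{BZ}.

\begin{theorem}[{\cite[Theorem 1.2]{SY17}}]\label{thm:torus}
The connected sum of the $n$-torus with a closed $n$-manifold admits no metric of positive scalar curvature.
\end{theorem}

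The next lemma adapts the Ricci perturbation from the rigidity part of the positive mass theorem \cite{SY79}.

\begin{lemma}\label{lem:ricci}
The Ricci tensor of $g$ vanishes on $U$.
\end{lemma}

\begin{proof}
Let $b=4(n-1)/(n-2)$. There is no metric on $N$ for which
\[
\mathcal E(w)=\int_N\big(b|\nabla w|^2+Rw^2\big)+2\int_{\partial N}Hw^2
\]
is positive definite. Indeed, for such a metric, the minimizer of $\mathcal E(w)-2\int_Nw-2\int_{\partial N}w$ would be a positive solution of $-b\Delta w+Rw=1$ with $b\,\partial_\nu w+2Hw=1$. Multiplying the metric by $w^{4/(n-2)}$, we would obtain $R>0$ and $H>0$. The double of $N$ would then carry a metric of positive scalar curvature by \cite[Theorem 5.7]{GL}. This contradicts Theorem \ref{thm:torus}.

Suppose that $\kappa=\int\eta|\Ric|^2>0$ for some non-negative $\eta\in C_c^\infty(U)$. Change the metric of $N$ by adding $-t\eta\Ric$, where $t>0$ is small. The new scalar curvature $R_t$ satisfies
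\[
R_t-R=O(t)\qquad\text{and}\qquad\int(R_t-R)=\kappa t+O(t^2).
\]
Let $w\in W^{1,2}(N)$ and $X=\|\nabla w\|_{L^2}$. The support of $\eta$ lies in a fixed smooth connected domain that is compactly contained in $U$ and reaches beyond $B_{2r_1}$. So the Poincar\'e inequality and \eqref{eq:hardy} give $\int_{\operatorname{spt}\eta}(w-\bar w)^2\lesssim X^2$. Expanding $w^2$ about $\bar w$ and using \eqref{eq:zero} and \eqref{eq:hardy}, we also have
\[
\Big|\int_ARw^2+2\int_{A'}Hw^2\Big|\leq o(1)\bar w^2+Cs^{\frac{n-2}2-\tau}|\bar w|X+Cs^{-\tau}X^2.
\]
We discard the non-negative terms involving $R$ and $H$ off $A$. For the perturbed metric we obtain
\[
\mathcal E(w)\geq\tfrac b2X^2+(\kappa t-Ct^2)\bar w^2-Ct(|\bar w|X+X^2)-o(1)(\bar w^2+X^2).
\]
This is positive definite if we choose $t$ small, then $s$ large, and then $i$ large. We have reached a contradiction.
\end{proof}

\begin{lemma}\label{lem:parallel}
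There is a positive function $y$ on $U$ with $\nabla^2y=0$ and $|\nabla y|=1$ that tends to zero at $\partial U$.
\end{lemma}

\begin{proof}
Let $y=y_{i,s}$ be harmonic on $N$, equal to zero on $\partial N\setminus T$, and equal to a positive constant on $T$. Choose the constant so that $\partial_ny$ has mean $1$ over $T$. Put $E=\int_N|\nabla^2y|^2$. Reilly's formula \cite{Reilly2} reads
\begin{equation}\label{eq:reilly}
E=-\int_N\Ric(\nabla y,\nabla y)-\int_{\partial N}H|\nabla y|^2.
\end{equation}
Apply \eqref{eq:hardy} to the functions $\partial_jy$, noting that $|\nabla\partial_jy|\lesssim|\nabla^2y|+r^{-1-\tau}|\nabla y|$. If $r_1$ is large, we can absorb the error term and obtain
\begin{equation}\label{eq:dy}
\int_{N\setminus B_{r_1}}\frac{|dy-dx_n|^2}{r^2}+\int_{\partial N\setminus B_{r_1}}\frac{|dy-dx_n|^2}{r}\lesssim1+E.
\end{equation}
We will show that $E\leq o(1)(1+E)$.

\emph{The shell $A$.} By \eqref{eq:dy} and $\tau>(n-2)/2$,
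\[
\int_A\Ric(\nabla y,\nabla y)+\int_{A'}H|\nabla y|^2=\int_A\Ric_{nn}+\int_{A'}H+o(1)(1+E).
\]
The Einstein tensor $G$ is divergence free. Integrate the divergence of $G(x_n\partial_n,\cdot)$ over $A$. The boundary term on $\{r=3s\}$ vanishes. The term on $\{r=s/2\}$ tends to zero as $i\to\infty$, by Lemma \ref{lem:ricci}. The term on $A'$ is $O(s^{n-2-2\tau})$, because $|x_n|\lesssim s^{1-\tau}$ there. Since $\nabla(x_n\partial_n)=dx_n\otimes\partial_n+O(s^{-\tau})$, we get $\int_AG_{nn}=o(1)$. With \eqref{eq:zero}, this gives $\int_A\Ric_{nn}+\int_{A'}H=o(1)$.

\emph{The region $2r_1\leq r\leq s/2$.} For fixed $s$, this part of $N$ converges to a subset of $\bar U$. Thus $\Ric\to0$ uniformly on it. By \eqref{eq:dy}, its contribution to the first integral in \eqref{eq:reilly} is $o(1)(1+E)$.

\emph{The core.} Let $\hat y=y/\sqrt{1+E}$ and $d=\dist(\cdot,\partial N)$. By \eqref{eq:dy} and standard estimates, $\hat y\lesssim d$ and $|\nabla\hat y|\lesssim1$ where $2r_1\leq r\leq4r_1$. The maximum principle gives $\hat y\lesssim1$ on $N\cap B_{4r_1}$. In $B_{5r_1}$ we have $H\geq0$ and the curvature is bounded. So $\Delta d\leq Cd$ in the barrier sense, and $d-d^2$ is superharmonic where $d$ is less than a fixed constant. Comparison with a multiple of this function gives
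\begin{equation}\label{eq:barrier}
\hat y\lesssim d\qquad\text{on }N\cap B_{4r_1}.
\end{equation}
The boundary of $(N\cap\bar B_{4r_1})\setminus U$ lies in $\partial N\cup Z\cup(\partial B_{4r_1}\setminus U)$. On this boundary, $d\to0$ uniformly as $i\to\infty$. By \eqref{eq:barrier} and the maximum principle, $\hat y\leq\epsilon_i$ on $(N\cap B_{4r_1})\setminus U$, with $0<\epsilon_i\to0$. Let $\zeta$ be a cut-off function that equals $1$ on $B_{2r_1}$ and vanishes outside $B_{4r_1}$. Testing $\Delta\hat y=0$ with $\zeta\min\{\hat y,\epsilon_i\}$ gives
\[
\int_{(N\cap B_{2r_1})\setminus U}|\nabla\hat y|^2\lesssim\epsilon_i.
\]
As $\Ric=0$ on $U$, the core also contributes $o(1)(1+E)$ to the first integral in \eqref{eq:reilly}.

The remaining boundary terms in \eqref{eq:reilly} are non-positive. Therefore $E=o(1)$. Along a diagonal sequence, $y_{i,s}$ converges locally smoothly on $U$ to a function $y\geq0$ with $\nabla^2y=0$. By \eqref{eq:dy}, the constant $|\nabla y|$ equals $1$, and hence $y>0$. Finally, $y$ tends to zero at $\partial U$. This follows from \eqref{eq:barrier} in the core and from standard boundary estimates in the end.
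\end{proof}

\begin{lemma}\label{lem:P}
The set $P=\bar U$ is a properly embedded Euclidean half-space that is disjoint from $\partial M$.
\end{lemma}

\begin{proof}
An integral curve of $\nabla y$ can leave $U$ only as $y\to0$. Hence $U$ is isometric to $\Gamma\times(0,\infty)$, where $\Gamma=\{y=1\}$ is complete and connected. The point $(z,t)$ has distance $t$ from $\partial U$, so it diverges in $M$ as $t\to\infty$. The curvature of $M$ at this point tends to zero and the injectivity radius tends to infinity. It follows that $\Gamma$ is flat and has no geodesic loops. So $\Gamma=\R^{n-1}$.

The normal exponential map of $\Gamma$ extends this isometry to an isometric immersion $F:\Hs\to M$. It is proper, because it is injective on the interior and bounded sets have finite volume. Thus $F(\partial\Hs)=\partial U$. This hypersurface is totally geodesic and unbounded, so it misses $\partial M$ by the strong maximum principle.

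Suppose that two points of $\partial\Hs$ have the same image. The two sheets are then tangent, with opposite inward normals. Being totally geodesic, they coincide. Continuing along geodesics, we see that $U$ lies on both sides of $\partial U$ everywhere. This is false in the end. So $F$ is an embedding.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:half}]
It remains to prove smooth convergence near a large disk in $\partial P$. The argument is a simple case of the maximum principles in \cite{SW,White}.

Let $(z,t)$ be Fermi coordinates along $\partial P$, with $t\geq0$ on $P$. Choose $\ell$ so large that $\partial P\cap B_{2r_1}\subset\{|z|<\ell-1\}$. We work in a thin neighborhood of $\{|z|\leq\ell+1,\ t=0\}$. Where $|z|\geq\ell-1$, the hypersurface $\Sigma_i$ is a single graph that converges to $\partial P$. The metric $g$ is smooth, and it is Euclidean for $t\geq0$. So its Christoffel symbols are $O(t^2)$.

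Let $\kappa>0$ be small and put $\phi=t+\kappa(1+|z|^2)$. For large $i$, we have $t<\kappa$ on $\Sigma_i$ in our neighborhood. Where $\phi\geq0$ and $t\leq\kappa$, we have $\nabla^2\phi=2\kappa\,dz^2+O(\kappa^2)$. The trace of $\nabla^2\phi$ over any hyperplane is therefore at least $\kappa$. Let $\zeta(z)$ be a cut-off function that equals $1$ for $|z|\leq\ell$ and $0$ for $|z|\geq\ell+1$. For $\theta\geq0$, the vector field $X_\theta=\zeta\,(\phi-\theta)_+^2\nabla\phi$ satisfies
\begin{equation}\label{eq:Xtheta}
\div_\Pi X_\theta\geq\kappa\,(\phi-\theta)_+^2\qquad\text{for every hyperplane }\Pi\text{, where }|z|\leq\ell.
\end{equation}
The first variation formula for $X_0$ gives $\kappa\int_{\Sigma_i}\phi_+^2\leq C+CH_i\int_{\Sigma_i}\phi_+^2$. As $H_i\to0$, the areas of the $\Sigma_i$ are locally bounded in $\{\phi>0\}$.

Let $V$ be a limiting stationary integral varifold in this set. Since $\partial P\subset Z$, monotonicity shows that $V$ has density at least one along $\partial P$. So $V'=V-|\partial P|$ is a stationary varifold, and it is supported in $\{|z|\leq\ell-1,\ t\leq0\}$. Testing with $X_{\kappa/2}$ and using \eqref{eq:Xtheta}, we see that $V'=0$ in $\{\phi>\kappa/2\}$. By Allard's theorem, near the disk $\{|z|\leq\ell,\ t=0\}$ the hypersurface $\Sigma_i$ is a single graph that converges smoothly.

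This graph and the one in Corollary \ref{cor:graph} together form a closed hypersurface. It is all of $\Sigma_i$, because $\Sigma_i$ is connected. The proposition follows.
\end{proof}

\section{Rigidity of almost Euclidean balls}\label{sec:ball}

Let $\Ba\subset\R^n$ be the closed unit ball, let $\Sp=\partial\Ba$, and let $p=e_n$. We write $\Ba_\epsilon=\Ba\setminus B(p,\epsilon)$ and $\Sp_\epsilon=\Sp\cap\Ba_\epsilon$. Fix exponents with $\max\{2,n/(1+\tau)\}<q_-<n<q_+$. For $\rho\in(0,1]$, define
\[
\|w\|_{k,\rho}=\sum_{q\in\{q_-,q_+\}}\rho^{1-n/q}\|w\|_{W^{k,q}(\Ba)}.
\]
We have $|w(x)|\lesssim\int|x-x'|^{1-n}(|w|+|\partial w|)(x')\,dx'$. Splitting this integral at $|x-x'|=\rho$ and using H\"older's inequality gives
\begin{equation}\label{eq:embed}
\|w\|_{L^\infty}\lesssim\|w\|_{1,\rho}
\end{equation}
uniformly in $\rho$. The same holds on $\Ba_\epsilon$ for each fixed small $\epsilon$.

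\begin{proposition}\label{prop:ball}
Let $g_i=\delta+\sigma_i$ be smooth metrics on $\Ba$ with $R\geq0$ and with $H=n-1$ on $\Sp$. Assume that $\|\sigma_i\|_{1,\rho_i}\to0$ for some $\rho_i\in(0,1]$. Assume also that, for every $\epsilon>0$, the metric $g_i$ is flat on $\Ba_\epsilon$ when $i$ is large. Then $(\Ba,g_i)$ is isometric to the Euclidean unit ball when $i$ is large.
\end{proposition}

We expand the scalar curvature to second order in a good gauge, as R.~Bartnik \cite{Bartnik} does for almost flat metrics on $\R^n$ and as S.~Brendle and F.~Marques \cite{BM} do on spherical caps. Unlike in \cite{BM}, the boundary metric is not prescribed. Instead, the constancy of $H$ forces a certain energy to be balanced about the center of the ball, while flatness forces it to concentrate at $p$.

\begin{proof}
By Lemma \ref{lem:gauge}, we may assume that the coordinate functions are $g_i$-harmonic and that $\partial_r$ is $g_i$-normal to $\Sp$. We omit the index. Note that $\sigma\to0$ in $L^\infty$ and in $W^{1,2}$. Suppose, for a contradiction, that along a subsequence
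\[
E:=\int_\Ba R+\|\sigma\|_{W^{1,2}}^2>0.
\]

\emph{Step 1: Curvature in these coordinates.} Let $\psi=\frac12\log\det g$. Since $g^{jk}\Gamma_{jk}^l=0$, we have $\div\sigma=d\psi+O(|\sigma||\partial\sigma|)$ and
\begin{equation}\label{eq:R}
\begin{gathered}
R=-\Delta_g\psi+Q,\\
Q=g^{jk}\Gamma_{jm}^l\Gamma_{kl}^m=-\tfrac14|\partial\sigma|^2+\tfrac12\partial_m\sigma_{lj}\,\partial_l\sigma_{mj}+O(|\sigma||\partial\sigma|^2).
\end{gathered}
\end{equation}
Let $\alpha=1/|\nabla r|$. Let $\gamma$ be the metric induced on the spheres $\{r=\text{const}\}$, and let $\gamma_0$ be the round metric on $\Sp$. Along $\Sp$ we have
\[
\nu=\alpha^{-1}\partial_r,\qquad\partial_r\gamma=2\alpha h,\qquad\partial_r\sigma_{rr}=2\alpha\,\partial_r\alpha.
\]
On $\Sp$, the function $\Delta_gr$ equals both $g^{jk}\partial_j\partial_kr=\tr_\gamma\gamma_0$ and $H/\alpha+\nu(1/\alpha)$. Also, $e^\psi=\alpha\,r^{1-n}\sqrt{\det\gamma/\det\gamma_0}$. Hence
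\[
\nu(\log\alpha)=H-\alpha\tr_\gamma\gamma_0,\qquad\nu(\psi)=2H-\alpha\tr_\gamma\gamma_0-(n-1)/\alpha.
\]
Let $\sigma^\top$ be the part of $\sigma$ tangent to the spheres, and let $\tr_\Sp\sigma$ be its trace. Using $H=n-1$, we obtain on $\Sp$
\begin{equation}\label{eq:bdry}
\begin{gathered}
\nu(\psi)=\tr_\Sp\sigma+O(|\sigma|^2),\\
\partial_r\sigma_{rr}=O(|\sigma|),\qquad\partial_r\sigma^\top=O(|\sigma|+|\hc|).
\end{gathered}
\end{equation}

\emph{Step 2: The energy is balanced.} The function $f=x_n$ is $g$-harmonic, and $\nu(f)=f/\alpha$. Expanding the identity $\int_\Sp\nu(f)\,d\mu_g=0$ gives
\[
\int_\Sp f\,(\tr_\Sp\sigma-\sigma_{rr})=O\Big(\int_\Sp|\sigma|^2\Big).
\]
We have $\psi=\frac12(\tr_\Sp\sigma+\sigma_{rr})+O(|\sigma|^2)$. So Green's formula and \eqref{eq:bdry} give
\begin{equation}\label{eq:green}
\int_\Ba f\Delta_g\psi\,dV_g=\int_\Sp f\,\big(\nu(\psi)-\psi/\alpha\big)\,d\mu_g=O\Big(\int_\Sp|\sigma|^2\Big).
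\end{equation}
Next,
\[
\partial_m\sigma_{lj}\,\partial_l\sigma_{mj}-|\div\sigma|^2=\partial_m\big(\sigma_{lj}\,\partial_l\sigma_{mj}-\sigma_{mj}\,\partial_l\sigma_{lj}\big).
\]
On $\Sp$, the normal component of the field in parentheses is $O(|\sigma|^2)$. Indeed, the terms with a radial derivative cancel. Each remaining term contains a mixed component of $\sigma$, which vanishes, or a mixed component of a tangential derivative of $\sigma$, which is $O(|\sigma|)$.

Multiplying \eqref{eq:R} by $\psi$, integrating, and using $R\geq0$ and \eqref{eq:bdry}, we also find
\[
\int_\Ba|d\psi|^2\lesssim\|\sigma\|_{L^\infty}E+\int_\Sp|\sigma|^2.
\]
Now multiply \eqref{eq:R} by $f$ and integrate. The last three displays give
\begin{equation}\label{eq:balance}
\Big|\int_\Ba f\,\big(R+\tfrac14|\partial\sigma|^2\big)\Big|\lesssim\|\sigma\|_{L^\infty}E+\int_\Ba|\sigma||\partial\sigma|+\int_\Sp|\sigma|^2.
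\end{equation}

\emph{Step 3: $\sigma/\sqrt E$ tends to zero weakly in $W^{1,2}$.} Fix a small $\epsilon>0$. Constants may now depend on $\epsilon$. The domain $\Ba_\epsilon$ is flat and simply connected, so there is an isometric immersion $z:(\Ba_\epsilon,g)\to\R^n$. Normalize it so that, over $\{|x|<\frac12\}$, the mean of $z-x$ is zero and the mean of $dz$ is symmetric and non-negative. We have
\[
dz^Tdz=\delta+\sigma\qquad\text{and}\qquad\partial_j\partial_kz=\Gamma_{jk}^l\partial_lz.
\]
The Poincar\'e inequality and \eqref{eq:embed} therefore give
\[
\|z-x\|_{W^{2,2}(\Ba_\epsilon)}\lesssim\sqrt E\qquad\text{and}\qquad\|z-x\|_{C^1(\Ba_\epsilon)}\to0.
\]
The hypersurface $z(\Sp_\epsilon)$ has Euclidean mean curvature $n-1$. Over $\Sp_{2\epsilon}$, it is the radial graph of a function $w$ with small $C^1$ norm and with $\|w\|_{L^2}\lesssim\sqrt E$. The zero function solves the same elliptic equation as $w$. Hence $\|w\|_{C^3(\Sp_{3\epsilon})}\lesssim\sqrt E$, and in particular
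\begin{equation}\label{eq:hc}
|\hc|\lesssim\sqrt E\qquad\text{on }\Sp_{4\epsilon}.
\end{equation}

Pass to a subsequence along which $\sigma/\sqrt E\rightharpoonup k$ in $W^{1,2}(\Ba)$ and $(z-x)/\sqrt E\rightharpoonup V$ in $W^{2,2}(\Ba_\epsilon)$ for every $\epsilon$. Then $k_{jl}=\partial_jV_l+\partial_lV_j$. The second derivatives of $V$ are combinations of first derivatives of $k$, so $V\in W^{2,2}(\Ba)$. The gauge conditions pass to the limit. They say that $\Delta V=0$ and that $k(x,\cdot)^\top=0$ on $\Sp$.

On $\Sp\setminus\{p\}$, the function $\langle V,x\rangle$ is the limit of $w/\sqrt E$. So it lies in the kernel of $\Delta_\Sp+n-1$ there. It belongs to $W^{1,2}(\Sp)$, and a point has zero capacity. Thus $\langle V,x\rangle=\langle a,x\rangle$ on $\Sp$ for some $a\in\R^n$. The harmonic field $v=V-a$ is tangent to $\Sp$, and $k(x,\cdot)^\top=0$ becomes $(\partial_rv)^\top=v$. By Lemma \ref{lem:kernel}, $v$ is an infinitesimal rotation. Hence $k=0$.

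The inclusion and the trace map from $W^{1,2}$ to $L^2$ are compact. We conclude that
\begin{equation}\label{eq:small}
\int_\Ba|\sigma|^2+\int_\Ba|\sigma||\partial\sigma|+\int_\Sp|\sigma|^2=o(E).
\end{equation}

\emph{Step 4: The energy concentrates at $p$.} On $\Ba_\epsilon$ the metric is flat and the coordinates are harmonic, so $\Delta_g\sigma_{jk}=O(|\partial\sigma|^2)$. Let $\eta$ be a cut-off function that is supported in $\Ba_{4\epsilon}$ and equals $1$ on $\Ba_{5\epsilon}$. Multiply by $\eta^2\sigma_{jk}$ and integrate. The mixed components of $\sigma$ vanish on $\Sp$. By \eqref{eq:bdry}, the boundary integrand is therefore $O(|\sigma|^2+|\sigma||\hc|)$. With \eqref{eq:hc} and \eqref{eq:small}, we obtain
\[
\int_{\Ba_{5\epsilon}}|\partial\sigma|^2=o(E).
\]
Also, $R=0$ on $\Ba_\epsilon$. Since $\epsilon$ is arbitrary and $f(p)=1$, the left-hand side of \eqref{eq:balance} is at least $(\frac14-o(1))E$. By \eqref{eq:small}, the right-hand side is $o(E)$. This contradiction shows that $\sigma=0$ for large $i$.
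\end{proof}

\section{Proofs of Theorems \ref{thm:main}, \ref{thm:center}, and \ref{thm:global}}\label{sec:proofs}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Suppose that there is a sequence as in Section \ref{sec:halfspace} in which no $\Omega_i$ is isometric to a Euclidean ball. Let $F:\Hs\to P$ be an isometry onto the half-space in Proposition \ref{prop:half}. We will parametrize $\Omega_i$ so that Proposition \ref{prop:ball} applies.

Let $\pi_i$ be the radial projection onto $S_i$, and let $\bar\nu$ be the outward normal of $S_i$. Let $\zeta$ be a cut-off function that equals $1$ near $0$ and vanishes on $[\frac18,\infty)$. For $x\in D_i$ outside a large fixed ball, put
\[
\Psi_i(x)=x+\zeta\big(\dist(x,S_i)/|x|\big)\,u_i(\pi_ix)\,\bar\nu(\pi_ix).
\]
By Corollary \ref{cor:graph}, $\Psi_i$ parametrizes $\Omega_i$ outside a fixed compact set, and $\Psi_i-\mathrm{id}$ satisfies the bounds \eqref{eq:u}. Hence
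\[
|\Psi_i^*g-\delta|+r|\partial(\Psi_i^*g)|\lesssim r^{-\tau}.
\]
The maps $\Psi_i$ converge locally in $C^2$ to a parametrization $\Psi$ of the end of $P$ by the end of $\Hs$.

Let $s$ be large, and consider $F^{-1}\circ\Psi$ on $\Hs\cap A_s$, rescaled to unit size. This map takes values in $\Hs$, preserves $\partial\Hs$, and pulls $\delta$ back to a metric that is $O(s^{-\tau})$-close to $\delta$ in $C^1$. Its second derivatives are thus $O(s^{-\tau})$, and it is $O(s^{-\tau})$-close in $C^2$ to an isometry of $\Hs$. We absorb this isometry into $F$. Then
\[
\Phi=F\circ\big(\mathrm{id}+\chi_s\,(F^{-1}\circ\Psi-\mathrm{id})\big)
\]
is a diffeomorphism from $\Hs$ onto $P$. It equals $F$ in $B_s$ and $\Psi$ outside $B_{2s}$.

Now $D_i\to\Hs$ and $\Omega_i\to P$ locally smoothly. For fixed $s$, we can therefore perturb $\Phi$ to diffeomorphisms $\Phi_i:D_i\to\Omega_i$ that equal $\Psi_i$ outside $B_{3s}$ and converge to $\Phi$ in $C^2$ on $B_{4s}$. For large $i$,
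\[
|\Phi_i^*g-\delta|+(s+|x|)\,|\partial(\Phi_i^*g)|\lesssim(s+|x|)^{-\tau}\qquad\text{on }D_i.
\]
Choose $s=s_i\to\infty$ so slowly that this holds and that $\rho_i=s_i/\lambda_i\to0$. Rescale $D_i$ to $\Ba$, and rotate so that the image of the origin converges to $p$. We obtain metrics $g_i=\delta+\sigma_i$ on $\Ba$, isometric to $(\Omega_i,\lambda_i^{-2}g)$, with $R\geq0$ and $H=n-1$. Since $q_\pm>n/(1+\tau)$, the last estimate gives $\|\sigma_i\|_{1,\rho_i}\lesssim s_i^{-\tau}\to0$.

Finally, $\lambda_i^{-1}\Omega_i$ converges to the unit ball about $e_n$, while $x_n=O(r^{1-\tau})$ on $\partial P$. So for every $\epsilon>0$ we have $\Omega_i\setminus B_{\epsilon\lambda_i}\subset P$ when $i$ is large. Thus $g_i$ is eventually flat outside any given neighborhood of $p$. By Proposition \ref{prop:ball}, $\Omega_i$ is isometric to a Euclidean ball for large $i$. This is a contradiction.
\end{proof}

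\begin{proof}[Proof of Corollary \ref{cor:iff}]
Given a sequence of such regions with diameters tending to infinity, the boundary of the half-space in Proposition \ref{prop:half} meets $K$. Conversely, each point of a Euclidean half-space lies on the boundary of arbitrarily large round balls contained in that half-space. These balls are stable CMC regions.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:three}]
The manifold $M$ is diffeomorphic to the complement of finitely many balls in $\R^3$; see \cite[Lemma 4.1]{HI}. So every connected closed surface in $M$, other than a component of $\partial M$, bounds a compact region together with part of $\partial M$.

By Theorem \ref{thm:main} and Proposition \ref{prop:half}, it suffices to show that connected closed stable CMC surfaces with areas tending to infinity cannot all lie in one bounded set. If they did, \cite[Proposition 2.1]{CCE} would produce, as a limit of these surfaces, a bounded complete totally geodesic immersion of a plane. By \cite[Proposition 3.1]{CCE}, a bounded complete minimal immersion with bounded second fundamental form is an embedding of a component of $\partial M$. This is a contradiction.
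\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:center}]
Suppose that $\Omega_i\supset B_i$ are stable CMC regions whose outer boundaries are not leaves. By Proposition \ref{prop:centered}, $\xi=0$. By Proposition \ref{prop:sphere} and connectedness, $\lambda_i^{-1}\Sigma_i$ converges in $C^2$ to the centered unit sphere. This contradicts Theorem \ref{thm:EK} (ii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:global}]
Take $t$ as in Theorem \ref{thm:center}, so large that $\bar B_t$ is connected and contains $K$. A stable CMC region that meets $K$ either contains $B_t$ or has outer boundary meeting $\bar B_t$. Apply Theorem \ref{thm:center} in the first case, and Theorem \ref{thm:main} with $\bar B_t$ in place of $K$ in the second.
\end{proof}

\appendix

\section{A Liouville theorem for Codazzi tensors}\label{app:codazzi}

\begin{lemma}\label{lem:liouville}
Let $S\subset\R^n$ be an affine hyperplane or a round sphere, and let $\tau\in(0,n-2)$ be a non-integer. Let $T$ be a continuous traceless symmetric $2$-tensor on $S\setminus\{0\}$ such that $\nabla_aT_{bc}=\nabla_bT_{ac}$ in the sense of distributions and $|T|\lesssim|x|^{-1-\tau}$. Then $T=0$.
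\end{lemma}

\begin{proof}
The system is elliptic, so $T$ is smooth. If $S$ is a hyperplane, the components of $T$ are harmonic. If $0\notin S$, they vanish because they decay. If $0\in S$, expand them in spherical harmonics. Each coefficient is a combination of two integer powers of $|x|$, or of $1$ and $\log|x|$. It cannot be $O(|x|^{-1-\tau})$ at both zero and infinity unless it vanishes.

Now let $S$ be a sphere, which we may take to have radius one, and let $\nu$ be its outward normal. The Codazzi equations and the symmetry of $T$ say that $T$ is closed as an $\R^n$-valued $1$-form. Since $S\setminus\{0\}$ is simply connected, $T=dW$ for a map $W$ with $|W|\lesssim|x|^{-\tau}$. The function $v=\langle W,\nu\rangle$ satisfies
\[
\nabla v=W^\top\qquad\text{and}\qquad\nabla^2v+v\,g_S=T.
\]
Hence $\Delta_Sv+(n-1)v=0$ and $|v|\lesssim1+|x|^{1-\tau}$. As $\tau<n-2$, the function $v$ is bounded when $n=3$ and is $o(|x|^{3-n})$ when $n\geq4$. So a singularity at the origin is removable. Therefore $v$ is a first spherical harmonic, and $T=0$.
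\end{proof}

\section{Harmonic coordinates on the ball}\label{app:gauge}

We use the notation of Section \ref{sec:ball}. For $x\in\Ba$ and $w\in\R^n$, we write $w^\top=w-\langle w,x\rangle x$.

\begin{lemma}\label{lem:kernel}
Let $v\in W^{2,2}(\Ba,\R^n)$ be harmonic, with $\langle v,x\rangle=0$ and $(\partial_rv)^\top=v$ on $\Sp$. Then $v=Ax$ for some $A\in\mathfrak{so}(n)$.
\end{lemma}

\begin{proof}
Let a subscript $k$ denote the component in the spherical harmonics of degree $k$. For every tangent field $w$ on $\Sp$,
\[
0=\int_\Sp\langle\partial_rv-v,w\rangle=\sum_k(k-1)\int_\Sp\langle v_k,w_k\rangle.
\]
Take $w=a^\top$ with $a\in\R^n$. Its non-zero components are $w_0=(1-\frac1n)a$ and $w_2=\frac1na-\langle a,x\rangle x$. As $v$ is tangent, we obtain $(\frac2n-1)\langle v_0,a\rangle=0$. Since $n\geq3$, this gives $v_0=0$. Taking $w=v$ now shows that $v$ is linear. A linear field that is tangent to $\Sp$ is skew.
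\end{proof}

\begin{lemma}\label{lem:gauge}
Let $g=\delta+\sigma$ be a smooth metric on $\Ba$. If $\|\sigma\|_{1,\rho}$ is less than a constant independent of $\rho$, there is a smooth diffeomorphism $y:\Ba\to\Ba$ such that $\Delta_gy=0$, such that $\nu(y)$ is parallel to $y$ on $\Sp$, and such that
\[
\|y-x\|_{2,\rho}+\|y_*g-\delta\|_{1,\rho}\lesssim\|\sigma\|_{1,\rho}.
\]
\end{lemma}

\begin{proof}
Consider first the following linear problem for a field $v$ and a matrix $A\in\mathfrak{so}(n)$:
\[
\Delta v=F_0\ \text{ in }\Ba,\qquad(\partial_rv-v)^\top-Ax=F_1^\top\ \text{ on }\Sp,\qquad\langle v,x\rangle=F_2\ \text{ on }\Sp.
\]
We require $v$ to be orthogonal in $L^2(\Sp)$ to the infinitesimal rotations. The boundary conditions are of Dirichlet type in the normal component and of Neumann type in the tangential components. The problem is thus elliptic. It is associated with the symmetric form $\int_\Ba\langle\partial v,\partial w\rangle-\int_\Sp\langle v,w\rangle$ on fields tangent to $\Sp$. By Lemma \ref{lem:kernel} and the Fredholm alternative, it has a unique solution $(v,A)$. The $L^q$ estimates of \cite{ADN} for $q=q_\pm$ give
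\[
\|v\|_{2,\rho}\lesssim\|F_0\|_{0,\rho}+\|F_1\|_{1,\rho}+\|F_2\|_{2,\rho}
\]
uniformly in $\rho$.

Put $y=x+v$, $X=g^{jk}x_j\partial_k$, and $W=X(y)-\langle X(y),y\rangle y$. We solve
\[
\Delta_gy=0\ \text{ in }\Ba,\qquad W^\top=Ax\ \text{ on }\Sp,\qquad|y|^2=1\ \text{ on }\Sp.
\]
This is the linear problem above with $F_2=-\frac12|v|^2$, and with $F_0,F_1$ consisting of terms that contain $\sigma$ or $\partial\sigma$ or are at least quadratic in $(v,\partial v)$. By \eqref{eq:embed}, the norms $\|\cdot\|_{1,\rho}$ and $\|\cdot\|_{2,\rho}$ are submultiplicative up to a uniform constant, and $\|w_1w_2\|_{0,\rho}\lesssim\|w_1\|_{1,\rho}\|w_2\|_{0,\rho}$. The contraction principle therefore gives a solution with $\|v\|_{2,\rho}\lesssim\|\sigma\|_{1,\rho}$. In particular, $v$ is small in $C^1$.

We claim that $A=0$. On $\Sp$ we have $W\perp y$, so $W=Ax+O(|A||v|)$. Moreover, $X=\theta\nu$ with $\theta$ close to $1$. Since $y$ is harmonic and $A$ is skew,
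\[
0=\int_\Sp\langle\nu(y),Ay\rangle\,d\mu_g=\int_\Sp\theta^{-1}\langle W,Ay\rangle\,d\mu_g\gtrsim|A|^2.
\]
Thus $A=0$ and $W=0$. This says that $\nu(y)$ is parallel to $y$.

Elliptic regularity shows that $y$ is smooth up to the boundary. It is $C^1$-close to the identity, it maps $\Sp$ to $\Sp$, and $|y|<1$ in the interior by the maximum principle. So $y$ is a diffeomorphism of $\Ba$. The estimate for $y_*g$ follows from the chain rule.
\end{proof}

\end{document}
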